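\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Large mass limit of the Yang--Mills--Higgs flow]{Large Mass Limit of the Yang--Mills--Higgs Flow and Mean Curvature Flow in Codimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gradient flow of the non-abelian Yang--Mills--Higgs energy on a closed $n$-manifold as the mass $m$ of the Higgs field tends to infinity. For well-prepared data, the energy and the magnetic charge concentrate at the rate $m^{-1/2}$ on a smooth mean curvature flow of codimension three. Away from it, the fields converge strongly to an abelian heat flow with a moving Dirac monopole singularity. For $n=4$ we also prove that the gauge flow stays smooth on the whole time interval, so that the result is unconditional. For $n\geq5$ the convergence holds up to the first singular time of the gauge flow, and unconditionally under a symmetry assumption.
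\end{abstract}

\maketitle

\section{Introduction}

Bogomolny \cite{Bo} observed that a Yang--Mills--Higgs field on $\R^3$, whose Higgs field has length $m$ at infinity, has energy at least $4\pi m$ times its magnetic charge. The monopole of Prasad--Sommerfield \cite{PS} attains this bound and has size $1/m$. In dimension $n\geq4$, fields of large mass should therefore concentrate on submanifolds of codimension three. This expectation underlies the programme of Donaldson--Segal \cite{DS}. Parise--Pigati--Stern \cite{PPS3} confirmed its variational part: the $SU(2)$ energy, divided by $m$, $\Gamma$-converges to a multiple of the $(n-3)$-dimensional area.

The dynamical problem is whether the gradient flow of this energy converges to the mean curvature flow (MCF). To our knowledge it has remained open in every dimension $n\geq4$. Let $(M,g)$ be a closed oriented Riemannian $n$-manifold, and let $G$ be a compact Lie group with an invariant inner product on its Lie algebra. For a $G$-connection $A$ with curvature $F$ and a section $\Phi$ of the adjoint bundle, the energy density and the charge form are
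\begin{equation}
e=\tfrac12|F|^2+\tfrac12|d_A\Phi|^2,\qquad Z=\la F\wedge d_A\Phi\ra=d\la\Phi,F\ra .
\end{equation}
The gradient flow of $\int_Me$ is
\begin{equation}\label{flow}
\p_tA=-d_A^*F-[\Phi,d_A\Phi],\qquad \p_t\Phi=-d_A^*d_A\Phi .
\end{equation}
The mass enters only through the initial data.

In this work we prove three statements about \eqref{flow}. First, the monopoles move by MCF. Second, the field in the complement of the monopoles becomes abelian and solves a linear heat system with sources on the moving submanifold. Third, in dimension four the solution does not blow up on any compact time interval on which the MCF is smooth.

The analogues in lower codimension are well understood. We refer to Ilmanen \cite{Il} for the Allen--Cahn equation, to Lin \cite{Lin}, Jerrard--Soner \cite{JSo} and Bethuel--Orlandi--Smets \cite{BOS} for the complex Ginzburg--Landau equation, and to Parise--Pigati--Stern \cite{PPS2} for the self-dual abelian Higgs model. The proofs in \cite{Il,BOS,PPS2} use a monotonicity formula with the scaling of the expected codimension. The known formula for \eqref{flow} has the scaling of codimension four \cite{HT}. The usual way to improve it would require $|F|\leq|d_A\Phi|$, which is false in general. A second obstacle, absent from the abelian models, is blow-up. The flow is energy critical for $n=4$ (see \cite{St,FH}), and even the Yang--Mills flow can blow up for $n\geq5$ \cite{Gr}. Waldron's long-time existence theorem \cite{Wa} concerns the four-dimensional flow without a Higgs field.

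We use instead the modulated energy method of Fischer--Laux--Simon \cite{FLS}, which goes back to Jerrard--Smets \cite{JSm} and Fischer--Hensel \cite{FiH}. Our guide is the work of Liu \cite{Liu} on potentials with high-dimensional wells. There the calibrated energy is bounded one order below the total energy, and this bound is combined with weak convergence to identify the flow in the bulk. Here the calibration is the Bogomolny term, written in the higher-dimensional form used in \cite{Ti,PPS3}. The total energy is of order $m$ and the modulated energy is of order one. Since an instanton bubble also has energy of order one, this bound does not exclude blow-up. We exclude it by showing that no energy is lost at order one.

We now fix the objects needed for the statement. Let $\Sigma_t\subset M$, $t\in[0,T]$, be a smooth MCF of closed, embedded, oriented submanifolds of dimension $n-3$. Let $H$ be the mean curvature vector and $\rho=\operatorname{dist}(\cdot,\Sigma_t)$. Let $\delta_{\Sigma_t}$ be the distributional $3$-form with $\int_M\zeta\wedge\delta_{\Sigma_t}=\int_{\Sigma_t}\zeta$. With the extension $\Theta$ of the volume form of $\Sigma_t$ defined in \eqref{Theta}, the modulated energy is
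\begin{equation}\label{E}
E(t)=\int_M\big(e\,\vol-\Theta\wedge Z\big)=:\int_Mq(F,d_A\Phi).
\end{equation}
Here $q$ is a non-negative quadratic form, which also makes sense for real-valued forms. Given $\kappa>0$, the error in the charge is measured by the flat norm
\begin{equation}
D(t)=\sup\Big\{\frac1m\int_M\zeta\wedge Z-\kappa\int_{\Sigma_t}\zeta\ :\ \|\zeta\|_{L^\infty}\leq1,\ \|d\zeta\|_{L^\infty}\leq1\Big\}.
\end{equation}
The far field is described by the gauge invariant quantities
\begin{equation}
\beta_m=\frac{\la\Phi,F\ra}{m},\qquad \varphi_m=\frac{|\Phi|^2-m^2}{2m}.
\end{equation}

\begin{theorem}\label{main}
For a sequence $m\to\infty$, let $(A_m,\Phi_m)$ be smooth solutions of \eqref{flow} with maximal intervals of existence $[0,T_m)$. Assume that
\begin{equation}\label{H1}
\|\Phi_m(0)\|_{L^\infty}\leq m,\qquad E_m(0)+m^{1/2}D_m(0)\leq C_1 .
\end{equation}

\noindent{\rm(i)} There is $C_2$ independent of $m$ such that, for $t\in[0,T]\cap[0,T_m)$ and $\chi\in C^1(M)$,
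\begin{gather}
E_m(t)\leq C_2,\qquad D_m(t)\leq C_2m^{-1/2},\label{c1}\\
\Big|\frac1m\int_M\chi\,e_m(t)-\kappa\int_{\Sigma_t}\chi\,d\mathcal H^{n-3}\Big|\leq C_2m^{-1/2}\|\chi\|_{C^1}.\label{c2}
\end{gather}

\noindent{\rm(ii)} Assume in addition that
\begin{equation}\label{H2}
(\beta_m,\varphi_m)(0)\to(\beta^{in},\varphi^{in})\ \text{ in }L^1\times W^{1,1},\qquad E_m(0)\to\int_Mq(\beta^{in},d\varphi^{in}).
\end{equation}
Then for every $t\in[0,T]$ with $t<\liminf T_m$,
\begin{equation}\label{c3}
\int_{M\setminus\Sigma_t}\rho^2\Big(\Big|F_m-\frac{\Phi_m}m\,\beta\Big|^2+\Big|d_{A_m}\Phi_m-\frac{\Phi_m}m\,d\varphi\Big|^2\Big)(t)\to0,
\end{equation}
where $(\beta,\varphi)$ is the unique distributional solution, with data $(\beta^{in},\varphi^{in})$, of
\begin{equation}\label{limit}
d\beta=\kappa\,\delta_{\Sigma_t},\qquad \p_t\beta+dd^*\beta=-\kappa\,\iota_H\delta_{\Sigma_t},\qquad \p_t\varphi-\Delta\varphi=-\kappa\,\mathcal H^{n-3}|_{\Sigma_t}.
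\end{equation}

\noindent{\rm(iii)} Assume \eqref{H1}, \eqref{H2} and $\|e_m(0)\|_{L^\infty}\leq C_1m^4$. If $n=4$, then for some $C_3$ and all large $m$,
\begin{equation}\label{c4}
T_m>T\qquad\text{and}\qquad e_m\leq C_3m^4\ \text{ on }M\times[0,T].
\end{equation}
The same holds for $n\geq5$ if the initial pairs are invariant, up to bundle automorphisms, under a fixed compact Lie group of isometries all of whose orbits have dimension at least $n-4$.
\end{theorem}

We add some comments. In dimension four, Theorem \ref{main} says that smooth solutions of \eqref{flow} converge to the curve shortening flow for as long as the latter is smooth and embedded. The group $G$ and the multiplicity $\kappa$ are arbitrary. The proof needs no gauge fixing, no classification of monopoles and no spectral estimate.

The theorem has two limitations. For $n\geq5$ without symmetry we prove no lower bound on $T_m$, so (i) and (ii) describe the flow only until its first singular time. Also, nothing is claimed after the MCF becomes singular.

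The next result shows that the hypotheses can be met. We identify $\mathfrak{so}(3)$ with Euclidean $\R^3$ and its cross product.

\begin{theorem}\label{init}
Let $\Sigma_0$ be the zero set of a transverse section of an oriented Euclidean vector bundle $V\to M$ of rank three. Then, for a suitable orientation of $\Sigma_0$, there are smooth $SO(3)$ pairs with adjoint bundle $V$ that satisfy \eqref{H1}, \eqref{H2} and $\|e_m(0)\|_{L^\infty}\leq C_1m^4$, with $\kappa=4\pi$. If $V$ and the section are invariant under a compact group of isometries, the pairs can be chosen invariant.
\end{theorem}

When $V$ is trivial these are $SU(2)$ pairs, and $\Sigma_0$ is any regular level set of a map $M\to\R^3$. For $n=4$ this includes every link bounding an embedded oriented surface, by the Pontryagin--Thom construction.

Section \ref{pre} sets up the geometry and states the modulated energy identity, which is proved in Appendix \ref{app}. Section \ref{est} contains the estimates and the strong convergence. Theorems \ref{main} and \ref{init} are proved in Sections \ref{proof} and \ref{data}.

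We write $X\lesssim Y$ for $X\leq CY$ with $C$ independent of $m$ and $t$, and $X\asymp Y$ if also $Y\lesssim X$. The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and inner product of $L^2(M)$. The index $m$ is often omitted.

\section{Preliminaries}\label{pre}

\subsection{Pairs as connections}
Let $S^1$ have length one and coordinate $\theta$, and orient $M\times S^1$ by $\vol\wedge d\theta$. All forms on $M\times S^1$ will be independent of $\theta$, and we identify integrals over $M\times S^1$ with integrals over $M$. Put
\[
\bA=A+\Phi\,d\theta,\qquad \bF=F+d_A\Phi\wedge d\theta .
\]
Then $\bF$ is the curvature of $\bA$, we have $e=\frac12|\bF|^2$, and \eqref{flow} is the Yang--Mills flow $\p_t\bA=-d_\bA^*\bF$. For every $(n-3)$-form $\zeta$ on $M$,
\begin{equation}\label{CW}
\zeta\wedge Z\wedge d\theta=\tfrac12\,\zeta\wedge\la\bF\wedge\bF\ra .
\end{equation}

We use the following standard facts on the Yang--Mills flow over a closed manifold \cite{DK,St,We}. Smooth data have a unique maximal smooth solution. If its existence time is finite, then its curvature is unbounded. The energy does not increase, and
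\begin{equation}\label{bochner}
(\p_t-\Delta)|\bF|^2\leq C(1+|\bF|)|\bF|^2,\qquad C=C(M,G).
\end{equation}
The second equation in \eqref{flow} gives
\begin{equation}\label{phi}
(\p_t-\Delta)\varphi_m=-m^{-1}|d_A\Phi|^2 .
\end{equation}
In particular the bound $|\Phi|\leq m$ is preserved.

\subsection{Geometry of the submanifolds}\label{geo}
Fix $r_0>0$ so that, for all $t$, the normal exponential map of $\Sigma_t$ is a diffeomorphism onto $\{\rho<2r_0\}$. Let $\pi$ be the nearest point projection, and call $\{\rho<r_0\}$ the tube. A vector is \emph{vertical} if it is tangent to a fibre of $\pi$, and \emph{horizontal} if it is orthogonal to the fibre.

Let $\eta$ be a smooth non-increasing function of $\rho^2$, compactly supported in the tube, with $0\leq\eta\leq1$ and $1-\eta\asymp\rho^2$ on $M$. Define
\begin{equation}\label{Theta}
J=|\pi^*\vol_{\Sigma_t}|,\qquad \Theta_1=J^{-1}\pi^*\vol_{\Sigma_t},\qquad \Theta=\eta\,\Theta_1 .
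\end{equation}
Thus $\Theta_1$ is the unit volume form of the horizontal space. Since $\pi^*\vol_{\Sigma_t}$ is closed,
\begin{equation}\label{dTheta}
d\Theta=-X^\flat\wedge\Theta_1,\qquad X:=\eta\nabla\log J-\nabla\eta .
\end{equation}
In Fermi coordinates $(x,y)$ the tangential block of the metric is $g_{\Sigma_t}-2\la\mathrm{II},y\ra+O(|y|^2)$, and the mixed block is $O(|y|)$. Hence $J=1+\la H,y\ra+O(|y|^2)$, and $X=H$ on $\Sigma_t$.

Let $\psi_t:\Sigma_0\to\Sigma_t$ satisfy $\p_t\psi_t=H$ and $\psi_0=\mathrm{id}$. Let $U_t:N\Sigma_0\to N\Sigma_t$ be the isometry given by normal parallel transport along the curves $t\mapsto\psi_t(x)$. The maps
\[
\exp_x(y)\mapsto\exp_{\psi_t(x)}(U_ty)
\]
preserve $\rho$ and commute with the projections. Cutting off their velocity outside the tube, we get a smooth vector field $B$ on $M$ whose flow $\Psi_t$ agrees with these maps on the tube. The MCF equation becomes
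\begin{equation}\label{BX}
B=H=X\quad\text{on }\Sigma_t .
\end{equation}

By the \emph{moving frame} we mean that every object is pulled back by $\Psi_t$. In this frame $\Sigma=\Sigma_0$, $\pi$ and $\eta$ do not depend on time, but the metric $g_t=\Psi_t^*g$ does. Put $S=\frac12\p_tg_t$. Along $\Sigma$, the map $d\Psi_t$ sends tangent spaces to tangent spaces and normal spaces isometrically to normal spaces. Therefore
\begin{equation}\label{S}
S(v,\cdot)=0\quad\text{on }\Sigma\text{ for every normal vector }v .
\end{equation}
We lift $\Psi_t$ to the principal bundle by the $A(t)$-horizontal lift of $B$. By Cartan's formula, the pulled-back connection satisfies
\begin{equation}\label{w}
w:=\p_t\bA=-d_\bA^*\bF+\iota_B\bF,\qquad \p_t\bF=d_\bA w .
\end{equation}

\subsection{Modulated energy method}
In the tube, let $W$ be the four-plane spanned by the vertical space and $\p_\theta$. Orient it so that $\Theta_1\wedge\vol_W$ is positive. Every $2$-form on $M\times S^1$ splits orthogonally as $\alpha=\alpha^++\alpha^-+\alpha^h$. Here $\alpha^+$ and $\alpha^-$ are self-dual and anti-self-dual on $W$, and every term of $\alpha^h$ has a horizontal factor. Outside the tube we set $\alpha^+=0$.

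Define symmetric operators by
\begin{equation}\label{Jdef}
\la\cJ_1\alpha,\alpha'\ra\,\vol\wedge d\theta=\Theta_1\wedge\la\alpha\wedge\alpha'\ra,\qquad \cJ=\eta\cJ_1,\qquad \cP=(1-\cJ)^{1/2}.
\end{equation}
Then $\cJ_1\alpha=\alpha^+-\alpha^-$, and \eqref{CW} gives
\begin{equation}
q(F,d_A\Phi)=\tfrac12|\cP\bF|^2,\qquad E=\tfrac12\|\cP\bF\|^2 .
\end{equation}
The operator $\cP$ is invertible off $\Sigma_t$. Its coefficients are Lipschitz, because $\sqrt{1-\eta}$ is. In the moving frame they depend smoothly on $t$ in the Lipschitz norm.

\begin{lemma}\label{coerc}
For every $2$-form $\alpha$,
\begin{equation}\label{co1}
|\cP\alpha|^2\asymp|\alpha-\alpha^+|^2+\rho^2|\alpha|^2 .
\end{equation}
For every unit vector $v\in TM$,
\begin{equation}\label{co2}
\big||d_A\Phi|^2-e\big|+\big|\la d_A\Phi,\iota_vF\ra\big|\lesssim|\bF|\,|\cP\bF| .
\end{equation}
\end{lemma}

\begin{proof}
Both claims are clear outside the tube. Inside it,
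\[
|\cP\alpha|^2=(1-\eta)|\alpha^+|^2+(1+\eta)|\alpha^-|^2+|\alpha^h|^2,
\]
which gives \eqref{co1}. A real self-dual form is a multiple of $e^{12}+e^{34}$ in a suitable orthonormal basis of $W$. Applying this to each Lie algebra component, we find
\begin{equation}\label{sd}
\la\iota_v\alpha^+,\iota_{v'}\alpha^+\ra=\tfrac12|\alpha^+|^2\la v_W,v'_W\ra,
\end{equation}
where $v_W$ is the projection of $v$ onto $W$. Since $\iota_{\p_\theta}\bF=-d_A\Phi$, both quadratic expressions in \eqref{co2} vanish when $\bF=\bF^+$. They are therefore $O(|\bF||\bF-\bF^+|)$.
\end{proof}

\begin{prop}\label{structure}
In the moving frame there are smooth fields of linear maps $L:\Lambda^2\to\Lambda^1$ and $R:\Lambda^2\to\Lambda^2$ with the following properties. They do not depend on the solution, $R$ is symmetric, and for every time-independent $2$-form $\alpha$,
\begin{equation}\label{LR}
|L\alpha|^2+|\la R\alpha,\alpha\ra|\lesssim|\cP\alpha|^2,\qquad \p_t\big(\tfrac12|\cP\alpha|^2\vol\big)=\la R\alpha,\alpha\ra\vol .
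\end{equation}
Moreover, every smooth solution of \eqref{flow} satisfies
\begin{equation}\label{weq}
w=-d_\bA^*(\cP^2\bF)+L\bF .
\end{equation}
\end{prop}

By \eqref{LR} we can write $L=\tilde L\cP$ and $R=\cP\tilde R\cP$ off $\Sigma$, with $\tilde L$ and $\tilde R$ bounded. Define the quadratic form
\begin{equation}\label{N}
\cN(w,\gamma)=-|w|^2+\la w,\tilde L\gamma\ra+\la\tilde R\gamma,\gamma\ra\leq-\tfrac12|w|^2+C|\gamma|^2 .
\end{equation}
By \eqref{w} and \eqref{LR}, $E'=(\cP^2\bF,d_\bA w)+(R\bF,\bF)$. So \eqref{weq} yields the modulated energy identity
\begin{equation}\label{identity}
\frac{dE}{dt}=\int_M\cN(w,\cP\bF).
\end{equation}
We also note that \eqref{LR} implies
\begin{equation}\label{compare}
|\cP_\tau\alpha|\asymp|\cP_t\alpha|\qquad\text{for all }\tau,t\in[0,T].
\end{equation}

\section{Estimates of the charge and the far field}\label{est}
Throughout this section we work in the moving frame.

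\begin{lemma}\label{basic}
Under \eqref{H1}, the bounds \eqref{c1} and \eqref{c2} hold, and
\begin{equation}\label{bounds}
\|\bF(t)\|^2\lesssim m,\qquad \int_0^t\|w\|^2\lesssim1\qquad\text{for }t\in[0,T]\cap[0,T_m).
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $E$ and $w$ follow from \eqref{N}, \eqref{identity} and Gr\"onwall's lemma. Testing $D(0)$ with a multiple of $\Theta$ gives $\int e(0)=E(0)+\int\Theta\wedge Z(0)\lesssim m$. The energy does not increase, so \eqref{bounds} holds.

We have $\frac12\p_t\la\bF\wedge\bF\ra=d\la w\wedge\bF\ra$. For a time-independent $(n-3)$-form $\zeta$, \eqref{CW} and \eqref{bounds} then give
\[
\Big|\int_M\zeta\wedge\big(Z(t)-Z(0)\big)\Big|\lesssim\|d\zeta\|_{L^\infty}\int_0^t\|w\|\,\|\bF\|\lesssim m^{1/2}\|d\zeta\|_{L^\infty}.
\]
Since $\Sigma$ is fixed and the metrics $g_t$ are uniformly equivalent, $D(t)\lesssim D(0)+m^{-1/2}$. Finally $\int\chi e=\int\chi\Theta\wedge Z+O(\|\chi\|_{L^\infty}E)$, and $\Theta$ restricts to the volume form of $\Sigma$. This proves \eqref{c2}.
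\end{proof}

From now on we also assume \eqref{H2}. Put $u=\Phi/m$. Then $|u|\leq1$ and $1-|u|^2=-2\varphi_m/m$. Integrating \eqref{phi} over $M$ in the original frame, we obtain
\begin{equation}\label{u}
\|1-|u(t)|^2\|_{L^1}\lesssim m^{-1}.
\end{equation}
The abelian components of the curvature and the velocity are the real forms
\[
f_m=\la u,\bF\ra=\beta_m+d\varphi_m\wedge d\theta,\qquad \omega_m=\la u,w\ra .
\]
We have $|\p_tu|\leq|w|/m$ and $|d_\bA u|\leq|\bF|/m$. So \eqref{w}, \eqref{weq} and the product rule give
\begin{align}
\p_tf_m&=d\omega_m+O\big(m^{-1}|w||\bF|\big),\label{ab1}\\
\omega_m&=-d^*(\cP^2f_m)+Lf_m+O\big(m^{-1}|\bF||\cP\bF|\big).\label{ab2}
\end{align}
By Lemma \ref{basic}, both error terms are $O(m^{-1/2})$ in $L^1$ of space-time.

Fix any times $t_m\in[0,T]\cap[0,T_m)$ converging to some $t_*$. We call a convergent sequence $s_m\in[0,t_m]$ \emph{admissible}. Write $f^{in}=\beta^{in}+d\varphi^{in}\wedge d\theta$. Forms in $L^1+H^{-1}$ can be tested against Lipschitz forms, and hence can be multiplied by $\cP$.

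\begin{lemma}\label{weak}
Along a subsequence, $\mathbf 1_{[0,t_m]}\omega_m$ converges weakly in $L^2((0,T)\times M)$ to some $\omega$. For $t\in[0,t_*]$ set
\[
a(t)=\int_0^t\omega,\qquad f(t)=f^{in}+da(t),\qquad \gamma(t)=\cP_tf(t).
\]
Then $\|\cP_\tau f(t)\|\lesssim1$ for all $\tau\in[0,T]$, and $\gamma$ is weakly continuous in $L^2$. For every admissible sequence $s_m\to s$,
\begin{equation}\label{wk}
f_m(s_m)\to f(s)\ \text{ in distributions},\qquad (\cP f_m)(s_m)\rightharpoonup\gamma(s)\ \text{ in }L^2 .
\end{equation}
Moreover, in the sense of distributions on all of $M$,
\begin{equation}\label{limeq}
d^*(\cP\gamma)=\tilde L\gamma-\omega\qquad\text{for a.e. }t\in(0,t_*).
\end{equation}
\end{lemma}

\begin{proof}
The weak limit exists by \eqref{bounds}. By \eqref{ab1} and \eqref{H2},
\[
f_m(s_m)-f^{in}-d\int_0^{s_m}\omega_m\to0\quad\text{in }L^1 .
\]
So $f_m(s_m)\to f(s)$ against Lipschitz forms. By \eqref{compare}, $|\cP_\tau f_m|\lesssim|\cP\bF|$, which is bounded in $L^2$. This gives the bound on $\cP_\tau f$ and \eqref{wk}. Since $a$ is continuous in $L^2$, the bounded curve $\gamma$ is weakly continuous. Finally, \eqref{limeq} is the limit of \eqref{ab2}.
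\end{proof}

Weak lower semicontinuity bounds the limiting energy from above. We need the opposite inequality, although $f$ is not square integrable near $\Sigma$. It follows from convexity, as in the chain rule for subdifferentials \cite[Lemme 3.3]{Br}.

\begin{lemma}\label{reverse}
Let $\cQ(t)=\frac12\|\gamma(t)\|^2$. For every $t\in[0,t_*]$,
\begin{equation}\label{rev}
\cQ(t)-\cQ(0)\geq\int_0^t\!\!\int_M\cN(\omega,\gamma).
\end{equation}
\end{lemma}

\begin{proof}
Let $Q_\tau(\alpha)=\frac12\|\cP_\tau\alpha\|^2$, computed with $g_\tau$. Fix $0<h<t$. For $s\in(0,t)$ put $s'=\min(s+h,t)$ and $b=a(s')-a(s)$. Both $b$ and $\cP_sdb=\cP_sf(s')-\gamma(s)$ lie in $L^2$.

The operator $\cP_sd$ is of first order and has Lipschitz coefficients. By Friedrichs' lemma \cite[Lemma 17.1.5]{Ho}, its commutator with a mollifier tends to zero strongly on $L^2$. Using a partition of unity, we find smooth $b_j$ with $b_j\to b$ and $\cP_sdb_j\to\cP_sdb$ in $L^2$. We test \eqref{limeq} with $b_j$ and let $j\to\infty$. Together with convexity this gives, for a.e. $s$,
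\[
Q_s(f(s'))-Q_s(f(s))\geq\big(\gamma(s),\cP_sdb\big)=\big(\tilde L\gamma(s)-\omega(s),\,b\big).
\]
Off $\Sigma$, the form $f(s')$ is locally square integrable and $\cP_\tau f(s')$ is the pointwise product. Thus \eqref{LR} gives
\[
Q_{s'}(f(s'))-Q_s(f(s'))=\int_s^{s'}\!\!\int_{M\setminus\Sigma}\la R_\tau f(s'),f(s')\ra\,\vol_\tau\,d\tau .
\]
We add these two relations, integrate over $s\in(0,t)$ and divide by $h$. The left side becomes $\cQ(t)-h^{-1}\int_0^h\cQ$. By the weak continuity of $\gamma$, its upper limit as $h\to0$ is at most $\cQ(t)-\cQ(0)$.

On the right side, $b/h\to\omega$ in $L^2((0,t)\times M)$. So the first term tends to $\int_0^t(\tilde L\gamma-\omega,\omega)$. In the second term, the range $s>t-h$ contributes $O(h)$. On the remaining range we use $s'$ as the variable of integration. The integrand is bounded by $C|\gamma(s')|^2$, by \eqref{LR} and \eqref{compare}, and is continuous in $\tau$. By dominated convergence the second term tends to $\int_0^t(\tilde R\gamma,\gamma)$.
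\end{proof}

\begin{prop}\label{strong}
Along the subsequence of Lemma \ref{weak}, every admissible sequence $s_m\to s$ satisfies
\begin{equation}
\big\|(\cP\bF_m)(s_m)-u_m(s_m)\,\gamma(s)\big\|\to0 .
\end{equation}
\end{prop}

\begin{proof}
Expanding the square and using \eqref{u} and \eqref{wk}, we get
\begin{equation}\label{d1}
\tfrac12\big\|(\cP\bF_m)(s_m)-u_m(s_m)\gamma(s)\big\|^2=E_m(s_m)-\cQ(s)+o(1).
\end{equation}
Extend $\gamma$ constantly beyond $t_*$. Let $\cN[\cdot\,;\cdot]$ be the symmetric bilinear form associated with $\cN$. Since $\tilde L$ and $\tilde R$ act only on the form indices,
\[
\cN(w,\cP\bF)=\cN(w-u\omega,\cP\bF-u\gamma)+2\cN[\omega_m,\cP f_m;\omega,\gamma]-|u|^2\cN(\omega,\gamma).
\]
By Lemma \ref{weak} and \eqref{u}, the integral of the last two terms over $(0,s_m)\times M$ tends to $\int_0^s\int_M\cN(\omega,\gamma)$. The first term is at most $C|\cP\bF-u\gamma|^2$, by \eqref{N}.

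We integrate \eqref{identity} over $(0,s_m)$ and subtract \eqref{rev}. By \eqref{H2} we have $E_m(0)\to\cQ(0)$. Hence
\begin{equation}\label{d2}
\limsup_m\big(E_m(s_m)-\cQ(s)\big)\leq C\int_0^s\lambda(t)\,dt,\qquad \lambda(t):=\limsup_m\|(\cP\bF_m-u_m\gamma)(t)\|^2 .
\end{equation}
Here we used Fatou's lemma for uniformly bounded functions. Taking $s_m=s<t_*$ in \eqref{d1} and \eqref{d2} gives $\lambda(s)\leq C\int_0^s\lambda$. So $\lambda=0$ on $[0,t_*)$. The claim now follows from \eqref{d1} and \eqref{d2} for any admissible sequence.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
Part (i) is contained in Lemma \ref{basic}. We now return to the original frame.

\begin{proof}[Proof of {\rm(ii)}]
Apply Section \ref{est} with $t_m=t$. By \eqref{co2}, \eqref{c2} and \eqref{bounds}, the measures $m^{-1}|d_A\Phi|^2\vol$ are bounded and converge to $\kappa\mathcal H^{n-3}|_{\Sigma_s}$ for every $s\leq t$. We test \eqref{phi} with solutions of the backward heat equation. This shows that $\varphi_m(s)\to\varphi(s)$ in distributions, where $\varphi$ solves the last equation in \eqref{limit}.

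By \eqref{wk}, $\beta_m(s)$ converges along the subsequence to some $\beta(s)$, and $f$ corresponds to $\beta+d\varphi\wedge d\theta$. Since $d\beta_m=Z/m$, the bound on $D_m$ gives $d\beta=\kappa\delta_{\Sigma_s}$.

Let $\omega'_m$ be the part of $\omega_m$ that does not contain $d\theta$. Since $\la\Phi,[\Phi,d_A\Phi]\ra=0$, we obtain from \eqref{flow} and \eqref{co2} that
\[
\omega'_m=\la u,-d_A^*F+\iota_BF\ra=-d^*\beta_m+\iota_B\beta_m+O\big(m^{-1}|\bF||\cP\bF|\big).
\]
In the original frame, \eqref{ab1} says that
\[
\p_t\beta_m+d\iota_B\beta_m+\iota_Bd\beta_m-d\omega'_m\to0\quad\text{in }L^1 .
\]
Therefore $\p_t\beta+dd^*\beta+\iota_Bd\beta=0$. By \eqref{BX}, this is the second equation in \eqref{limit}.

The difference of two solutions $\beta$ with the same data is closed. So it solves the Hodge heat equation with zero data, and vanishes by duality. Thus the limit does not depend on the subsequence. Proposition \ref{strong} and \eqref{co1} now give \eqref{c3}.
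\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
For $n=4$ the symmetry assumption holds with the trivial group, so we treat both cases together. A solution with bounded curvature can be continued. Hence, if \eqref{c4} fails, there are a subsequence, points $x_m$ and times $\tau_m\in[0,T]\cap[0,T_m)$ such that
\[
K_m:=|\bF_m|(x_m,\tau_m)=\max_{M\times[0,\tau_m]}|\bF_m|,\qquad K_m/m^2\to\infty .
\]
Put $r=K_m^{-1/2}$, so that $mr\to0$.

By \eqref{bochner}, $(\p_t-\Delta)|\bF|^2\leq CK_m|\bF|^2$ on $[0,\tau_m]$. The maximum principle gives $K_m^2\lesssim e^{CK_m\tau_m}m^4$, and so $\tau_m\geq r^2$ for large $m$. The parabolic mean value inequality yields
\[
K_m^2\lesssim r^{-n-2}\int_{\tau_m-r^2}^{\tau_m}\int_{B_r(x_m)}e .
\]
Thus $\int_{B_r(x_m)}e(t_m)\gtrsim r^{n-4}$ at some time $t_m\leq\tau_m$.

By uniqueness for \eqref{flow}, $e(t_m)$ is invariant under the group. Near each point of $M$ the group has $n-4$ pointwise independent Killing fields. By compactness of $M$, the orbit of $x_m$ therefore contains $N\asymp r^{4-n}$ points at mutual distance at least $4r$. Let $O_m$ be the union of the balls of radius $2r$ about these points, so that $|O_m|\asymp r^4$. Choose a cut-off $0\leq\chi\leq1$ supported in $O_m$, equal to one on the balls of radius $r$, with $|\nabla\chi|\lesssim1/r$. Then
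\[
I_m:=\int_M\chi^2e(t_m)\geq c>0 .
\]
On the other hand $Z=d\la\Phi,F\ra$ and $|\Phi|\leq m$. Hence
\[
\Big|\int_M\chi^2\Theta\wedge Z\Big|\lesssim\frac mr\int_M\chi|F|\lesssim\frac mr\,|O_m|^{1/2}I_m^{1/2}\lesssim mr\,I_m^{1/2}.
\]
Since $mr\to0$, it follows that for large $m$
\[
\frac12\int_{O_m}|\cP\bF_m(t_m)|^2\geq I_m-Cmr\,I_m^{1/2}\geq\frac c2 .
\]
Pass to a subsequence along which $t_m$ converges, and apply Proposition \ref{strong} with $s_m=t_m$. Since $|u_m|\leq1$, $\gamma(t_*)\in L^2$ and $|O_m|\to0$, the left side tends to zero. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{init}: construction of initial data}\label{data}
Let $\sigma$ be the given section. Let $A^0$ be a metric connection on $V$, with covariant derivative $\nabla$ and curvature $F^0$. Along $\Sigma_0$, the map $\nabla\sigma$ vanishes on $T\Sigma_0$ and is an isomorphism from $N\Sigma_0$ to $V$.

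Multiply $\sigma$ by a field of positive symmetric endomorphisms of $V$ that equals $(\nabla\sigma\,\nabla\sigma^{\mathsf T})^{-1/2}$ on $\Sigma_0$. The zero set is unchanged, and the isomorphism becomes an isometry. We orient $\Sigma_0$ so that this isometry reverses orientation.

Put $r=|\sigma|$, so that $r\asymp\rho$, and $\nu=\sigma/r$. The Prasad--Sommerfield profiles
\[
h=m\coth(mr)-\frac1r,\qquad k=\frac{mr}{\sinh(mr)}
\]
satisfy
\begin{equation}\label{ode}
r^2h'=1-k^2,\qquad k'=-hk,\qquad 0\leq m-h\leq\min(m,1/r).
\end{equation}
We define
\begin{equation}
A_m=A^0-(1-k)\,\nu\times\nabla\nu,\qquad \Phi_m=h\,\nu .
\end{equation}
These are smooth on $M$, because $h/r$ and $(1-k)/r^2$ are smooth functions of $r^2$. Clearly $|\Phi_m|\leq m$. In the symmetric case, $A^0$ and the endomorphism field can be made invariant by averaging, and then $(A_m,\Phi_m)$ is invariant.

\subsection{The modulated energy}
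Let $\Omega(v,v')=\la\nu,\nabla_v\nu\times\nabla_{v'}\nu\ra$, and let $F^0_\perp$ be the part of $F^0$ orthogonal to $\nu$. Using $d_{A^0}(\nu\times\nabla\nu)=2\Omega\,\nu+F^0_\perp$, we compute
\begin{equation}\label{curv}
\begin{split}
F_m&=F^0-(1-k)F^0_\perp-(1-k^2)\,\Omega\,\nu+k'\,dr\wedge(\nu\times\nabla\nu),\\
d_{A_m}\Phi_m&=h'\,dr\,\nu+hk\,\nabla\nu .
\end{split}
\end{equation}
Hence $|\bF_m|\lesssim\min(m^2,r^{-2})$, and in particular $e_m\lesssim m^4$.

In the flat model $\sigma(y)=y$ on $\R^3$ we have $*dr=r^2\Omega$ and $*\nabla\nu=dr\wedge(\nu\times\nabla\nu)$. There \eqref{ode} gives $F_m=-*d_{A_m}\Phi_m$. On $M$, the terms of \eqref{curv} without $F^0$ are the pull-back of the flat fields at $\sigma(x)\in V_x$ by the linear map $\nabla\sigma(x)$. Up to an error $O(r)$, this map is the projection onto the vertical space followed by an orientation reversing isometry. Self-duality on $W$ is the equation $F=*d_A\Phi$ on the vertical space. Therefore $|\bF_m-\bF_m^+|\lesssim1+r|\bF_m|$, and \eqref{co1} gives
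\begin{equation}\label{dom}
|\cP\bF_m|^2\lesssim r^{-2}\in L^1(M).
\end{equation}
Set
\[
\beta^{in}=\la F^0,\nu\ra-\Omega,\qquad \varphi^{in}=-1/r .
\]
By \eqref{curv}, $(F_m,d_{A_m}\Phi_m)\to(\beta^{in}\nu,d\varphi^{in}\nu)$ pointwise off $\Sigma_0$. By \eqref{dom} and dominated convergence, $E_m(0)\to\int q(\beta^{in},d\varphi^{in})<\infty$.

\subsection{The charge and the far field}
We have $\varphi_m=(h^2-m^2)/2m$ and $d\varphi_m=m^{-1}hh'\,dr$. These converge pointwise to $\varphi^{in}$ and $d\varphi^{in}$, and are dominated by $1/r$ and $Cr^{-2}$ respectively. So $\varphi_m\to\varphi^{in}$ in $W^{1,1}$. Next,
\[
\beta_m=\frac hm\Big(\la F^0,\nu\ra-(1-k^2)\Omega\Big),\qquad |\beta_m-\beta^{in}|\lesssim r^{-2}\min\Big(1,\frac1{mr}\Big).
\]
Thus $\|\beta_m-\beta^{in}\|_{L^1}\lesssim m^{-1}\log m$, and \eqref{H2} is proved.

Off $\Sigma_0$, the form $\beta^{in}\nu$ is the curvature of $A^0-\nu\times\nabla\nu$, a connection for which $\nu$ is parallel. So $\beta^{in}$ is closed there, by the Bianchi identity. Near $\Sigma_0$ it equals, up to $O(1/r)$, the solid angle form of the normal spheres, whose flux is $4\pi$ by our choice of orientation. Stokes' theorem outside a shrinking tube gives $d\beta^{in}=4\pi\delta_{\Sigma_0}$. Since $Z/m=d\beta_m$, we conclude that $D_m(0)\lesssim m^{-1}\log m$. This proves \eqref{H1} and Theorem \ref{init}. \qed

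\appendix
\section{Proof of Proposition \ref{structure}}\label{app}

\emph{The operator $L$.} Let $b$ be a smooth $1$-form with values in the adjoint bundle. By \eqref{Jdef}, the Bianchi identity, Stokes' theorem and \eqref{dTheta},
\[
(\cJ\bF,d_\bA b)=\int\Theta\wedge d\la\bF\wedge b\ra=\int\Theta_1\wedge\la\bF\wedge X^\flat\wedge b\ra=(\iota_X\cJ_1\bF,b).
\]
Thus $d_\bA^*(\cJ\bF)=\iota_X\cJ_1\bF$. Since $\bF=\cP^2\bF+\cJ\bF$, equation \eqref{w} becomes \eqref{weq} with
\[
L\alpha=\iota_B\alpha-\iota_X\cJ_1\alpha=\iota_{B-X}\alpha+\iota_X(1-\cJ_1)\alpha .
\]
This is defined on all of $M$, because $X$ is compactly supported in the tube. By \eqref{BX} we have $|B-X|\lesssim\rho$, and $(1-\cJ_1)\alpha^+=0$. So $|L\alpha|\lesssim\rho|\alpha|+|\alpha-\alpha^+|\lesssim|\cP\alpha|$.

\emph{The operator $R$.} In the tube write $S=S^h+S'$, where $S^h$ is the horizontal--horizontal block. By \eqref{S}, $|S'|\lesssim\rho$. In the moving frame $\Theta_1$ is the fixed simple form $\pi^*\vol_{\Sigma_0}$ divided by its $g_t$-length. The logarithmic time derivative of this length is $-\tr S^h$. Hence $\p_t\Theta=(\tr S^h)\Theta$. For a fixed $2$-form $\alpha$ and an orthonormal frame, differentiating $\frac12|\cP\alpha|^2\vol$ therefore gives
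\[
\la R\alpha,\alpha\ra=\tfrac12(\tr S)|\alpha|^2-\sum_{i,j}S_{ij}\la\iota_i\alpha,\iota_j\alpha\ra-\tfrac12(\tr S^h)\la\cJ\alpha,\alpha\ra .
\]
Outside the tube this is $O(|\alpha|^2)=O(|\cP\alpha|^2)$. Inside the tube, the terms containing $S^h$ are
\[
\tfrac12(\tr S^h)|\cP\alpha|^2-\sum_{i,j}S^h_{ij}\la\iota_i\alpha^h,\iota_j\alpha^h\ra=O(|\cP\alpha|^2).
\]
The remaining terms are $\frac12(\tr S')|\alpha|^2-\sum_{i,j}S'_{ij}\la\iota_i\alpha,\iota_j\alpha\ra$. The trace of $S'$ equals its trace over $W$. So by \eqref{sd} this quadratic form vanishes when $\alpha=\alpha^+$. It is therefore bounded by
\[
C\rho\,|\alpha|\,|\alpha-\alpha^+|\lesssim\rho^2|\alpha|^2+|\alpha-\alpha^+|^2\lesssim|\cP\alpha|^2 .
\]
This proves \eqref{LR}. \qed

\end{document}
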